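\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{note}[theorem]{Note}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\K}{\mathbb{K}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\begin{center}
\LARGE\bf A linear bound for the length of a matrix algebra
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Let $V$ be an $n$-dimensional vector space over a field, and let $S$ be a set of linear transformations of $V$. The \emph{length} of $S$ is the least $\ell$ such that the products of at most $\ell$ elements of $S$ span the algebra generated by $S$. In 1984 Paz conjectured that $\ell\le 2n-2$. Even a bound linear in $n$ has been an open problem; the best general bound known to us is $2n\log_2n+4n-4$, due to Shitov. We prove that
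\[
 \ell\le\sqrt{14/3}\;n-2<2.161\,n-2
\]
for every $S$ and every field. The proof attaches to $S$ a parameter array with values in a skew field. If $\ell$ is too large, this array produces a second system of linear transformations, which determines the first but is too small to do so. We also prove the conjecture of Paz for $n\le8$, and we show that an absolutely irreducible system is determined by the traces of words of length less than $4.33\,n$. We do not prove the bound $2n-2$ in general.
\end{abstract}

\section{The length of a set of linear transformations}

In this paper $\K$ is a field and $V$ is a vector space over $\K$ of finite dimension $n\ge1$. We write $E=\End(V)$, and $I$ for the identity of $E$. All algebras are associative and have an identity.

\begin{definition}
Let $S\subseteq E$. For $t\ge0$ let $L_t$ be the span of the products of at most $t$ elements of $S$. Thus $L_0=\K I$. Put $L_{-1}=0$. The \emph{length} $\ell(S)$ is the least $t\ge0$ such that $L_t=L_{t+1}$.
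\end{definition}

The space $L_{\ell(S)}$ is the algebra generated by $S$. Our subject is the following conjecture.

\begin{conjecture}[Paz \cite{Paz}]\label{conj:paz}
If $S$ generates $E$, then $\ell(S)\le2n-2$.
\end{conjecture}

\begin{note}
The value $2n-2$ is attained by a nilpotent Jordan block together with the matrix unit in the opposite corner. Paz \cite{Paz} proved the bound $\lceil(n^2+2)/3\rceil$. Pappacena \cite{Pap} lowered this to $O(n^{3/2})$, and Shitov \cite{Shi} lowered it to $2n\log_2n+4n-4$. Conjecture \ref{conj:paz} was proved for $n\le4$ in \cite{Paz}, for $n=5$ in \cite{Shi}, and for $n=6$ in \cite{KM}. It also holds when $S$ contains a nonderogatory transformation \cite{GLMS}. As far as we know, no linear bound has been established without an additional hypothesis on $S$.
\end{note}

Here are our main results. In both of them $S$ is arbitrary.

\begin{theorem}\label{thm:main}
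For every $S\subseteq E$ we have $\ell(S)\le\sqrt{14/3}\;n-2$.
\end{theorem}

\begin{theorem}\label{thm:small}
If $n\le8$, then $\ell(S)\le2n-2$ for every $S\subseteq E$.
\end{theorem}

The proof has some resemblance to the work of Nomura and Terwilliger on sharp tridiagonal pairs \cite{NT}. They study an irreducible system whose generators move a flag by at most one step. A one-dimensional end of the flag gives a trace functional, and values of this functional make up a parameter array \cite[Section 7]{NT}. They then produce a second system with the same array, namely the dual, and compare it with the first; the comparison is expressed by a bilinear form for which the generators are self-adjoint \cite[Sections 10, 11]{NT}.

We work with the flag $L_0\subseteq L_1\subseteq\cdots$. A functional at the end of the flag gives a parameter array and a bilinear form of the same kind (Section \ref{sec:array}). If the flag is long, it has a narrow step, and there the form has small rank. From this we build a second system, of dimension less than $n$ over a skew field (Sections \ref{sec:flat}, \ref{sec:second}). Comparing the two systems gives a contradiction (Sections \ref{sec:compare}, \ref{sec:proof}).

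The main outside results that we use are the rank formula for linear matrices over the free skew field, and the theorems of Bergman and Small--Warfield on algebras of slow growth. They are stated as Theorems \ref{thm:rank} and \ref{thm:ring}.

\section{The shape}

We first reduce to the irreducible case. The following lemma is known \cite{Mar,Shi}.

\begin{lemma}\label{lem:reduce}
Let $W$ be a nonzero proper subspace of $V$ that is invariant under $S$. Let $\ell_1,\ell_2$ be the lengths of the sets induced by $S$ on $W$ and $V/W$. Then $\ell(S)\le\ell_1+\ell_2+1$.
\end{lemma}

\begin{proof}
Write a product of $\ell_1+\ell_2+2$ elements of $S$ as $w_1w_2$, where $w_i$ has $\ell_i+1$ factors. There exist $u_i\in L_{\ell_i}$ such that $w_1-u_1$ vanishes on $W$ and $w_2-u_2$ maps $V$ into $W$. Then $(w_1-u_1)(w_2-u_2)=0$, so $w_1w_2\in L_{\ell_1+\ell_2+1}$.
\end{proof}

The length does not change if we replace $S$ by a basis of its span, or if we extend $\K$. By Lemma \ref{lem:reduce}, induction on $n$, and Burnside's theorem, it is enough to prove Theorems \ref{thm:main} and \ref{thm:small} under the following assumption. It is in force through Section \ref{sec:proof}.

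\begin{assumption}
The field $\K$ is algebraically closed, and $S=\{A_1,\ldots,A_d\}$ generates $E$. We write $A_0=I$, $\ell=\ell(S)$, and $m=\ell+2$.
\end{assumption}

\begin{definition}\label{def:shape}
For $t\ge0$ put $\rho_t=\dim L_t/L_{t-1}$. We call $\{\rho_t\}_{t=0}^{\ell}$ the \emph{shape} of $S$. Let $k$ be the least positive integer such that $\rho_k\le k$.
\end{definition}

We have $\rho_t\ge1$ for $0\le t\le\ell$, and $\rho_{\ell+1}=0$. In particular $k\le m-1$. Moreover
\begin{equation}\label{eq:sum}
 \sum_{t=0}^{\ell}\rho_t=n^2,\qquad\qquad \rho_t\ge t+1\quad(0\le t<k).
\end{equation}

Let $F$ be the free $\K$-algebra on the letters $z_1,\ldots,z_d$, and let $F_t$ be the span of the words of length at most $t$. Let $\pi:F\to E$ be the homomorphism that sends $z_i\mapsto A_i$. Thus $\pi(F_t)=L_t$.

\section{Pencils}

In this section we collect some linear algebra.

\begin{definition}
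A \emph{pencil} $R$ consists of finite-dimensional $\K$-spaces $R^-,R^+$ and linear maps $\sigma_0,\ldots,\sigma_d:R^-\to R^+$. A \emph{morphism} of pencils is a pair of linear maps that commutes with each $\sigma_i$. Subpencils, quotients, sums and intersections are taken componentwise. The \emph{size} of $R$ is $\dim R^-$, and its \emph{defect} is
\[
 \delta(R)=\dim R^+-\dim R^-.
\]
We call $R$ \emph{admissible} if every subpencil has nonnegative defect. We call $R$ \emph{balanced} if it is admissible and $\delta(R)=0$.
\end{definition}

Pencils are the representations of a generalized Kronecker quiver, and the balanced ones are semistable in the sense of King \cite{King}. The defect is additive on short exact sequences. A subpencil of an admissible pencil is admissible.

\begin{lemma}\label{lem:bal}
The following {\rm(i), (ii)} hold.
\begin{itemize}
\item[\rm(i)] If $R\subseteq X$ and both $R$, $X/R$ are admissible, then $X$ is admissible.
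\item[\rm(ii)] A morphism from a balanced pencil to an admissible pencil has balanced kernel and balanced image.
\end{itemize}
\end{lemma}

\begin{proof}
(i): For $Y\subseteq X$ we have $\delta(Y)=\delta(Y\cap R)+\delta((Y+R)/R)\ge0$.

(ii): The kernel and the image are admissible, and their defects have sum $0$.
\end{proof}

Let $D$ be the free skew field over $\K$ on $x_0,\ldots,x_d$ \cite{Cohn}. All $D$-spaces are left $D$-spaces, and all tensor products are over $\K$. For a pencil $R$ define the $D$-linear map
\[
 \Lambda_R:D\otimes R^-\to D\otimes R^+,\qquad
 y\otimes u\mapsto\sum_{i=0}^d yx_i\otimes\sigma_iu.
\]
The rank formula of Cohn and Fortin--Reutenauer reads as follows.

\begin{theorem}[{\cite[Theorem 1]{FR}}]\label{thm:rank}
For every pencil $R$, the $D$-dimension of $\ker\Lambda_R$ is the maximum of $-\delta(Y)$ over the subpencils $Y$ of $R$.
\end{theorem}

Let $Q(R)$ be the cokernel of $\Lambda_R$. For $\xi\in R^+$ let $\bar\xi$ be the image of $1\otimes\xi$ in $Q(R)$. A morphism $R\to X$ induces a $D$-linear map $Q(R)\to Q(X)$.

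\begin{lemma}\label{lem:Q}
The following {\rm(i)--(iii)} hold.
\begin{itemize}
\item[\rm(i)] If $R$ is admissible, then $\Lambda_R$ is injective and $\dim_DQ(R)=\delta(R)$.
\item[\rm(ii)] If $R\subseteq X$ and $X/R$ is balanced, then $Q(R)\to Q(X)$ is bijective.
\item[\rm(iii)] If $R$ is admissible, $\xi\in R^+$ and $\bar\xi=0$, then $\xi\in T^+$ for some balanced subpencil $T$ of $R$.
\end{itemize}
\end{lemma}

\begin{proof}
(i): This follows from Theorem \ref{thm:rank}.

(ii): The map $\Lambda_{X/R}$ is bijective by (i). Apply the snake lemma.

(iii): We may assume $\xi\ne0$. Let $R'=(R^-,R^+/\K\xi)$. Then $Q(R')=Q(R)$ has dimension $\delta(R')+1$, so $R'$ is not admissible by (i). Take a subpencil of $R'$ with negative defect, and let $T$ be its preimage in $R$. Then $\xi\in T^+$ and $\delta(T)\le0$. Since $R$ is admissible, $T$ is balanced.
\end{proof}

\begin{definition}
Let $\bE$ be the pencil with $\bE^-=\bE^+=E$ and $\sigma_iu=A_iu$ for $0\le i\le d$.
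\end{definition}

A subpencil of $\bE$ is a pair of subspaces $(R^-,R^+)$ of $E$ such that $L_1R^-\subseteq R^+$. Right multiplication by an element of $E$ is a morphism $\bE\to\bE$.

\begin{lemma}\label{lem:ideal}
The pencil $\bE$ is balanced. Its balanced subpencils are the pairs $(J,J)$ with $J$ a left ideal of $E$. Their sizes are divisible by $n$.
\end{lemma}

\begin{proof}
Since $A_0=I$, every subpencil $R$ satisfies $R^-\subseteq R^+$. So $\delta(R)\ge0$, with equality if and only if $R^-=R^+$. In that case $R^-$ is a left ideal, because $S$ generates $E$. A left ideal of $E$ is a direct sum of copies of $V$.
\end{proof}

\section{The parameter array and its bilinear form}\label{sec:array}

Fix a nonzero linear functional $\varphi:E\to\K$ that vanishes on $L_{\ell-1}$. The map $\Lambda=\Lambda_{\bE}$ is a bijection of $D\otimes E$, by Lemmas \ref{lem:Q}(i) and \ref{lem:ideal}. It commutes with right multiplication by $E$.

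\begin{definition}
The \emph{parameter array} of $S,\varphi$ is the $\K$-linear map
\[
 h:E\to D,\qquad h(u)=(1\otimes\varphi)\bigl(\Lambda^{-1}(1\otimes u)\bigr).
\]
For $w\in F$ we write $h(w)$ for $h(\pi(w))$. For $u,v\in E$ put $\langle u,v\rangle=h(uv)$.
\end{definition}

This form satisfies $\langle uA_i,v\rangle=\langle u,A_iv\rangle$. We will study its rank on the members of the flag.

\begin{definition}
Let $a,e\ge0$. Let $r(a,e)$ be the dimension of the $D$-space spanned by the maps $\langle u,\cdot\rangle:L_e\to D$ with $u\in L_a$. By an \emph{$(a,e)$-cut} we mean a subpencil $R$ of $\bE$ such that
\[
 L_a\subseteq R^+,\qquad\qquad \varphi(R^-L_e)=0.
\]
\end{definition}

The number $r(a,e)$ is the rank of the matrix $(h(uv))$ whose rows and columns are indexed by the words in $F_a$ and $F_e$. It is nondecreasing in $a$ and in $e$.

\begin{lemma}\label{lem:cut}
The number $r(a,e)$ is the least defect of an $(a,e)$-cut.
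\end{lemma}

\begin{proof}
Let $P=\{u\in E\mid\varphi(uL_e)=0\}$. Let $X=(P,E/L_a)$, with the maps induced from $\bE$. An element $y\in D\otimes L_a$ gives the zero map $L_e\to D$ if and only if $\Lambda^{-1}y\in D\otimes P$. The map $\Lambda^{-1}$ identifies the space of these $y$ with $\ker\Lambda_X$. Hence
\[
 \dim_D\ker\Lambda_X=\dim L_a-r(a,e).
\]
The subpencils of $X$ are the pairs $Y=(R^-,R^+/L_a)$ with $R$ an $(a,e)$-cut, and $-\delta(Y)=\dim L_a-\delta(R)$. Now apply Theorem \ref{thm:rank}.
\end{proof}

\begin{corollary}\label{cor:rho}
We have $h(I)\ne0$, and $1\le r(t,\ell-t)\le\rho_t$ for $0\le t\le\ell$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem:ideal}, a $(0,0)$-cut of defect $0$ would give a left ideal that contains $I$ and lies in $\ker\varphi$. This is impossible, so $r(0,0)\ge1$. The pair $(L_{t-1},L_t)$ is a $(t,\ell-t)$-cut of defect $\rho_t$.
\end{proof}

\section{The form at a narrow step of the flag}\label{sec:flat}

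In this section we show that a small value of $\rho_t$ makes $r$ constant on a large region. The arguments are skew field versions of familiar facts about Hankel matrices. Lemma \ref{lem:flat} is a flat extension theorem, as in \cite{HK,CF}. The second half of the proof of Proposition \ref{prop:flat} follows the idea of Massey's bound for linear recurrences \cite{Mas}.

For a $\K$-linear map $g:F\to D$, let $r_g(a,e)$ be the rank of the matrix $(g(uv))$ indexed by the words in $F_a$ and $F_e$.

\begin{lemma}\label{lem:flat}
Suppose $r(a,e)=r(a+1,e+1)=b$. Then there exists a $\K$-linear map $g:F\to D$ such that {\rm(i), (ii)} hold.
\begin{itemize}
\item[\rm(i)] $g=h$ on $F_{a+e+2}$.
\item[\rm(ii)] $\min\{i+1,b\}\le r_g(i,j)\le b$ for all $i\ge0$ and $j\ge b-1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $u\in F_{a+1}$ let $[u]$ be the map $F_{e+1}\to D$, $v\mapsto h(uv)$. These maps span a $D$-space $H$ of dimension $b$. Since $r(a,e+1)=b$, the $[u]$ with $u\in F_a$ span $H$. Since $r(a+1,e)=b$, an element of $H$ is determined by its restriction to $F_e$.

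For $\eta\in H$ and a letter $z$, let $\eta z$ be the element of $H$ such that $(\eta z)(v)=\eta(zv)$ for $v\in F_e$. It exists because we may take $[u]z=[uz]$ for $u\in F_a$. In this way $F$ acts on $H$ from the right by $D$-linear maps. By induction on word length,
\[
 [1]u=[u]\quad(u\in F_{a+1}),\qquad\qquad(\eta v)(1)=\eta(v)\quad(v\in F_{e+1}).
\]
Therefore $g(w)=([1]w)(1)$ satisfies (i).

Let $H_i$ be the $D$-span of $[1]F_i$. Then $H_0\ne0$, $H_a=H$, and $H_{i+1}=H_i+\sum_zH_iz$. So the $H_i$ increase strictly until they reach $H$, and $\dim H_i\ge\min\{i+1,b\}$.

Let $G_j$ consist of the $\eta\in H$ such that $(\eta v)(1)=0$ for all $v\in F_j$. Then $G_0\ne H$ and $G_{e+1}=0$. Also $G_{j+1}$ consists of the $\eta\in G_j$ such that $\eta z\in G_j$ for every letter $z$. So the $G_j$ decrease strictly until they reach $0$, and $G_j=0$ for $j\ge b-1$. For such $j$ we have $r_g(i,j)=\dim H_i$. This gives (ii).
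\end{proof}

\begin{proposition}\label{prop:flat}
Let $0\le t\le\ell$ and $p=\rho_t$. Suppose $p\le\min\{t,\ell-t\}$ and $3p\le m$. Then there exist integers $b,\tau$ such that {\rm(i)--(iii)} hold.
\begin{itemize}
\item[\rm(i)] $1\le b\le p$ and $\tau\ge m-p-b$.
\item[\rm(ii)] $r(a,e)=b$ whenever $a,e\ge b-1$ and $a+e\le2b-2+\tau$.
\item[\rm(iii)] $\dim L_{b-1}\ge b(b+1)/2$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $c_i=r(t-i,\ell-t-i)$ for $0\le i\le p$. By Corollary \ref{cor:rho},
\[
 p\ge c_0\ge c_1\ge\cdots\ge c_p\ge1.
\]
Let $i$ be least such that $c_i=c_{i+1}$, and put $b=c_i$. Then $1\le b\le p-i$. Lemma \ref{lem:flat} gives a map $g$ that agrees with $h$ on $F_{\ell-2i}$. Let $N\le\ell$ be greatest such that $g=h$ on $F_N$, and put $\tau=N-2b+2$. Then
\begin{equation}\label{eq:tau}
 \tau\ge\ell-2i-2b+2\ge m-2p\ge p.
\end{equation}
Assertion (ii) follows from Lemma \ref{lem:flat}(ii). For $0\le a\le b-1$ we also obtain
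\[
 \rho_a\ge r(a,\ell-a)\ge r(a,b-1)=r_g(a,b-1)\ge a+1,
\]
and this gives (iii).

To prove (i) it remains to show that $\ell-N\le p-b$. We may assume $N<\ell$. Choose a word $w$ of length $N+1$ such that $h(w)\ne g(w)$. Write $w=w'_jw''_j$, where $w'_j$ has length $j$. Let $\Omega$ be the set of integers $j$ such that
\[
 \max\{b,\;N+1-\ell+t\}\le j\le\min\{t,\;N+1-b\}.
\]
Then
\begin{equation}\label{eq:Omega}
 |\Omega|=\min\{\ell-N,\;t-b+1,\;\ell-t-b+1,\;\tau\}.
\end{equation}
Choose words $u_1,\ldots,u_b$ and $v_1,\ldots,v_b$ in $F_{b-1}$ such that the matrix $(g(u_\alpha v_\beta))$ is invertible. Let $C_h$ be the matrix $(h(uv))$ with rows $u_1,\ldots,u_b$ and $w'_j$ $(j\in\Omega)$, and with columns $v_1,\ldots,v_b$ and $w''_j$ $(j\in\Omega)$. Define $C_g$ in the same way. The row words lie in $F_t$ and the column words lie in $F_{\ell-t}$, so $C_h$ has rank at most $p$.

The matrix $C_h-C_g$ vanishes in its first $b$ rows and first $b$ columns, since the corresponding words have length at most $N$. Its entry for $w'_jw''_{j'}$ is zero if $j<j'$ and nonzero if $j=j'$. So its lower right block is invertible. Since $C_g$ has rank $b$, this block is the Schur complement of the upper left $b\times b$ block of $C_h$. Therefore $b+|\Omega|\le p$. By the hypotheses and \eqref{eq:tau}, each of the last three terms in \eqref{eq:Omega} exceeds $p-b$. Hence $\ell-N=|\Omega|\le p-b$.
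\end{proof}

\section{A second system}\label{sec:second}

The following assumption applies to this section and the next.

\begin{assumption}\label{ass:flat}
We are given positive integers $b,\tau$ such that $r(a,e)=b$ whenever $a,e\ge b-1$ and $a+e\le2b-2+\tau$.
\end{assumption}

If $R,X$ are $(a,e)$-cuts then so are $R\cap X$ and $R+X$, and
\[
 \delta(R\cap X)+\delta(R+X)=\delta(R)+\delta(X).
\]
So the $(a,e)$-cuts of least defect are closed under intersection, and one of them is contained in all the others.

\begin{definition}
For $0\le i\le\tau$, let $R_i$ be the smallest $(b-1+i,b-1)$-cut of defect $b$.
\end{definition}

\begin{lemma}\label{lem:chain}
For $0\le i<\tau$ the following {\rm(i), (ii)} hold.
\begin{itemize}
\item[\rm(i)] $R_i\subseteq R_{i+1}$, and $R_{i+1}/R_i$ is balanced.
\item[\rm(ii)] $R_iA\subseteq R_{i+1}$ for all $A\in S$.
\end{itemize}
\end{lemma}

\begin{proof}
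Put $a=b-1+i$.

(i): The pencil $R_{i+1}$ is an $(a,b-1)$-cut of defect $b$, so it contains $R_i$. Every subpencil between $R_i$ and $R_{i+1}$ is an $(a,b-1)$-cut, so its defect is at least $b$.

(ii): Since $r(a,b)=b$, there is an $(a,b)$-cut of defect $b$. It is also an $(a,b-1)$-cut, so it contains $R_i$. Hence $\varphi(R_i^-L_b)=0$. It follows that $R_iA+R_{i+1}$ is an $(a+1,b-1)$-cut, so its defect is at least $b$.

Let $Y$ be the kernel of the morphism $R_i\to\bE/R_{i+1}$ induced by right multiplication by $A$. The image is $(R_iA+R_{i+1})/R_{i+1}$, which has nonnegative defect. So $\delta(Y)\le b$. Also $L_a\subseteq Y^+$, since $L_aA\subseteq L_{a+1}$. Thus $Y$ is an $(a,b-1)$-cut of least defect contained in $R_i$. Therefore $Y=R_i$.
\end{proof}

By Lemmas \ref{lem:Q} and \ref{lem:chain}(i), the inclusions identify $Q(R_0),\ldots,Q(R_\tau)$ with a single $D$-space $Q$ of dimension $b$. Right multiplication by $A_j$ induces a map $Q(R_i)\to Q(R_{i+1})$ for $0\le i<\tau$. These maps commute with the identifications, so they all give the same $D$-linear transformation of $Q$. We write it as $\eta\mapsto\eta z_j$. Thus $Q$ is a $(D,F)$-bimodule. This is our second system.

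\begin{definition}
Let $\operatorname{Ann}Q=\{f\in F\mid Qf=0\}$ and $B=F/\operatorname{Ann}Q$. Let $B_t$ be the image of $F_t$ in $B$.
\end{definition}

\begin{lemma}\label{lem:relations}
We have $F_\tau\cap\ker\pi\subseteq\operatorname{Ann}Q$. Consequently $\dim B_t/B_{t-1}\le\rho_t$ for $1\le t\le\tau$.
\end{lemma}

\begin{proof}
For $\xi\in R_0^+$ and $f\in F_\tau$ we have $\xi\pi(f)\in R_\tau^+$ and $\bar\xi f=\overline{\xi\pi(f)}$. Indeed this holds for words by induction on their length, and it is linear in $f$. The elements $\bar\xi$ span $Q$ over $D$, and the first assertion follows. For $t\le\tau$ it shows that $B_t/B_{t-1}$ is a quotient of $L_t/L_{t-1}$.
\end{proof}

\section{Comparing the two systems}\label{sec:compare}

By Lemma \ref{lem:relations}, the short relations of $S$ hold in $B$. We now give a condition under which every relation of $B$, of whatever length, holds for $S$.

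\begin{proposition}\label{prop:special}
Suppose $R_{i+1}/R_i$ has size less than $n$ for some $0\le i<\tau$. Then $\operatorname{Ann}Q\subseteq\ker\pi$.
\end{proposition}

\begin{proof}
Write $R=R_i$ and $X=R_{i+1}$.

\emph{Step 1: $R$ has no nonzero balanced subpencil.} Let $J$ be the sum of the left ideals of $E$ contained in $R^-$, and let $A\in S$. Then $(JA,JA)$ is a balanced subpencil of $X$. The kernel of $(JA,JA)\to X/R$ is balanced by Lemma \ref{lem:bal}(ii). By Lemma \ref{lem:ideal} the size of the image is divisible by $n$, so it is $0$. Thus $JA\subseteq R^-$, and so $JA\subseteq J$. Hence $J$ is a two-sided ideal of $E$. We have $R^-\ne E$ since $\delta(R)>0$. Therefore $J=0$, and the claim follows from Lemma \ref{lem:ideal}.

\emph{Step 2: a free extension of $X$.} For $c\ge0$ let $F'_c$ be the span of the nonempty words in $F_c$. View $X\otimes F_c$ and $R\otimes F'_c$ as direct sums of copies of $X$ and $R$. By Lemma \ref{lem:chain}(ii) there is a morphism
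\[
 \partial:R\otimes F'_c\to X\otimes F_c,\qquad
 \xi\otimes z_jw\mapsto\xi\otimes z_jw-\xi A_j\otimes w.
\]
Let $M_c$ be its cokernel, so that $M_0=X$. The component of $\partial y$ of greatest word length equals that of $y$. It follows that for $c\ge1$ the natural morphism $M_{c-1}\to M_c$ is injective, and that its cokernel is a direct sum of copies of $X/R$. So for fixed $c$ there is a chain of subpencils
\[
 R=Y_0\subseteq Y_1\subseteq\cdots\subseteq Y_s=M_c,\qquad
 Y_\nu/Y_{\nu-1}\cong X/R\quad(1\le\nu\le s).
\]
By Lemma \ref{lem:bal}(i), the pencils $M_c$ and $M_c/Y_\nu$ are admissible. The rule $\xi\otimes w\mapsto\xi\pi(w)$ vanishes on the image of $\partial$, so it defines a morphism $\mu:M_c\to\bE$.

\emph{Step 3: $\mu$ vanishes on every balanced subpencil $T$ of $M_c$.} The pencil $T_\nu=T\cap Y_\nu$ is the kernel of $T\to M_c/Y_\nu$, so it is balanced. By Step 1 we have $T_0=0$. Suppose $\mu(T_{\nu-1})=0$. Then $\mu(T_\nu)$ is a quotient of $T_\nu/T_{\nu-1}$, which embeds in $X/R$. So $\mu(T_\nu)$ has size less than $n$. It is balanced by Lemma \ref{lem:bal}(ii), so it is $0$ by Lemma \ref{lem:ideal}. By induction $\mu(T)=0$.

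\emph{Step 4: conclusion.} Let $f\in\operatorname{Ann}Q$, and choose $c$ such that $f\in F_c$. We have $I\in R^+$; let $\zeta\in M_c^+$ be the class of $I\otimes f$. The morphism $X\otimes F_c\to M_c$ induces a $D$-linear map $\psi:Q\otimes F_c\to Q(M_c)$. By the definition of $\partial$,
\[
 \psi(\eta\otimes z_jw)=\psi(\eta z_j\otimes w)\qquad(z_jw\in F_c)
\]
for $\eta=\bar\xi$ with $\xi\in R^+$, and hence for all $\eta\in Q$. Therefore
\[
 \bar\zeta=\psi(\bar I\otimes f)=\psi(\bar If\otimes1)=0.
\]
By Lemma \ref{lem:Q}(iii), $\zeta$ lies in a balanced subpencil of $M_c$. By Step 3 we obtain $\pi(f)=\mu(\zeta)=0$.
\end{proof}

Next we recall some ring theory. We write GKdim for Gelfand--Kirillov dimension.

\begin{theorem}\label{thm:ring}
Let $C$ be a quotient algebra of $F$, and let $C_t$ be the image of $F_t$.
\begin{itemize}
\item[\rm(i)] {\rm(Bergman \cite[Lemma 2.4, Theorem 2.5]{KL})} If $\dim C_t/C_{t-1}\le t$ for some $t\ge1$, then $\operatorname{GKdim}C\le1$.
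\item[\rm(ii)] {\rm(Small--Warfield \cite{SW})} If $C$ is prime and $\operatorname{GKdim}C\le1$, then $C$ satisfies a polynomial identity.
\item[\rm(iii)] {\rm(Posner; see \cite{Row})} If $C$ is prime and satisfies a polynomial identity, then inverting its nonzero central elements gives a finite-dimensional central simple algebra over the fraction field of its center.
\end{itemize}
\end{theorem}

\begin{proposition}\label{prop:nb}
Suppose $k\le\tau$, and suppose $R_{i+1}/R_i$ has size less than $n$ for some $0\le i<\tau$. Then $n\le b$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:relations} we have $\dim B_k/B_{k-1}\le\rho_k\le k$, so $\operatorname{GKdim}B\le1$.

Take a composition series of the $(D,F)$-bimodule $Q$. The annihilator in $F$ of each factor is a prime ideal. In a suitable order, the product of these ideals annihilates $Q$, so it lies in $\ker\pi$ by Proposition \ref{prop:special}. Since $\ker\pi$ is prime, it contains the annihilator of some factor $Q'$. Let $C=F/\operatorname{Ann}Q'$. Then $C$ is a prime quotient of $B$, and $E$ is a quotient of $C$.

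Let $Z$ be the center of $C$, and let $\K'$ be its fraction field. Since $\operatorname{GKdim}Z\le1$, the field $\K'$ has transcendence degree at most $1$ over the algebraically closed field $\K$. By Tsen's theorem its Brauer group is trivial. By Theorem \ref{thm:ring}(ii), (iii), there exists $\nu\ge1$ such that
\[
 C\subseteq C\otimes_Z\K'\cong\operatorname{Mat}_\nu(\K').
\]
A nonzero element of $Z$ acts as a nonzero endomorphism of the simple bimodule $Q'$, so it acts invertibly. Hence $\operatorname{Mat}_\nu(\K')$ acts faithfully on $Q'$ by $D$-linear maps. Its $\nu$ diagonal matrix units split $Q'$ into $\nu$ nonzero $D$-subspaces. Therefore $\nu\le b$.

By the Amitsur--Levitzki theorem \cite{Row}, the algebra of $j\times j$ matrices over a field satisfies the standard identity of degree $2\nu$ if and only if $j\le\nu$. So $C$ satisfies this identity, and so does its quotient $E$. Therefore $n\le\nu\le b$.
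\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:small}}\label{sec:proof}

We first turn the previous three sections into a lower bound on the shape. Recall that $m=\ell+2$, and recall $k$ from Definition \ref{def:shape}.

\begin{proposition}\label{prop:shape}
Let $p\ge0$ be an integer such that
\begin{equation}\label{eq:p}
 p<n,\qquad 3p\le m,\qquad k\le m-2p,\qquad n(m-2p)+p^2/2\ge n^2.
\end{equation}
Then
\begin{equation}\label{eq:shape}
 \rho_t\ge\min\{t+1,\;\ell+1-t,\;p+1\}\qquad\qquad(0\le t\le\ell).
\end{equation}
\end{proposition}

\begin{proof}
Suppose $\rho_t\le\min\{t,\ell-t,p\}$ for some $t$. The conditions \eqref{eq:p} remain true when $p$ is decreased, so we may assume $p=\rho_t$. Take $b,\tau$ from Proposition \ref{prop:flat}. Then $\tau\ge m-2p\ge k$, and Assumption \ref{ass:flat} holds. Since $b\le p<n$, Proposition \ref{prop:nb} shows that each of the $\tau$ balanced pencils $R_{i+1}/R_i$ has size at least $n$. Since $L_{b-1}\subseteq R_0^+$,
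\[
 n^2\ge\dim R_\tau^+\ge\frac{b(b+1)}2+n\tau>\frac{b^2}2+n(m-p-b).
\]
The last expression is decreasing in $b$ for $b\le n$, so it is at least $p^2/2+n(m-2p)$. This contradicts \eqref{eq:p}.
\end{proof}

Put $j=p+1$. If \eqref{eq:p} holds and $2j\le m$, then summing \eqref{eq:shape} gives
\begin{equation}\label{eq:trap}
 n^2\ge\sum_{i=1}^{j}(m+1-2i)=j(m-j).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $3m^2>14n^2$. Then $m>2.16\,n$. Put $M=m-k\ge1$, and
\[
 p=\bigl\lfloor\min\{0.68\,n,\;M/2\}\bigr\rfloor,\qquad\qquad j=p+1.
\]
The first three conditions in \eqref{eq:p} are immediate. The fourth holds because $p\le0.68\,n$ gives
\[
 n(m-2p)+p^2/2\ge(2.16-1.36+0.2312)\,n^2>n^2.
\]
Also $j\le n<m/2$, so \eqref{eq:trap} applies. If $j>0.68\,n$, then $j(m-j)>0.68\cdot1.48\,n^2>n^2$, a contradiction. Hence $j\le0.68\,n$, and therefore $p=\lfloor M/2\rfloor$. This gives
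\[
 M/2<j\le M,\qquad\qquad k>m-2j>0.8\,n>j.
\]
We estimate $\rho_t$ by \eqref{eq:sum} for $t<k$, and by \eqref{eq:shape} for $t\ge k$. For $t\ge k$ we have $t+1>j$, and $\ell+1-t$ runs through $1,\ldots,M-1$. Thus
\begin{align*}
 n^2&\ge\frac{k(k+1)}2+\sum_{v=1}^{M-1}\min\{v,j\}
 =\frac{k(k+1)}2+jM-\frac{j(j+1)}2\\
 &\ge\frac{k^2}2+jM-\frac{j^2}2
 \ge\frac{k^2}2+\frac{3M^2}8
 =\frac{3m^2}{14}+\frac{(4k-3M)^2}{56}.
\end{align*}
This contradicts $3m^2>14n^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Theorem \ref{thm:main} gives $m\le2n$ for $n\le6$, and $m\le2n+1$ for $n=7,8$. So there are two cases to exclude. By \eqref{eq:sum} we have $k(k+1)/2\le n^2$.

Suppose $n=7$ and $m=15$. Then $k\le9$. If $k\le7$, then $p=4$ satisfies \eqref{eq:p}, and \eqref{eq:trap} gives $49\ge50$. If $k\in\{8,9\}$, then $p=3$ satisfies \eqref{eq:p}. Using \eqref{eq:sum} for $t\le7$ and \eqref{eq:shape} for $t\ge8$, we obtain $49\ge36+18$.

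Suppose $n=8$ and $m=17$. Then $k\le10$. If $k\le7$, then $p=5$ satisfies \eqref{eq:p}, and \eqref{eq:trap} gives $64\ge66$. If $k\in\{8,9\}$, take $p=4$ and split the sum as above to obtain $64\ge36+30$. If $k=10$, take $p=3$ and split the sum after $t=9$ to obtain $64\ge55+18$.

Each of these inequalities is false.
\end{proof}

\section{Traces, isomorphisms, and bilinear forms}

We return to an arbitrary field $\K$, and to the two questions raised in \cite{NT}: which traces determine a system, and when are its generators self-adjoint? Put
\[
 N_n=\bigl\lfloor2\sqrt{14/3}\;n\bigr\rfloor-2,
\]
and note that $N_n<4.33\,n$. For a word $w$ and a sequence $\mathbf A=(A_1,\ldots,A_d)$ of $n\times n$ matrices, let $w(\mathbf A)$ be the corresponding product.

\begin{corollary}\label{cor:trace}
Let $\mathbf A,\mathbf A'$ be sequences of $d$ matrices in $\operatorname{Mat}_n(\K)$. Suppose $\tr w(\mathbf A)=\tr w(\mathbf A')$ for all words $w$ of length at most $N_n$. Then this equation holds for all words. If moreover each of $\mathbf A,\mathbf A'$ generates $\operatorname{Mat}_n(\K)$, then $\mathbf A,\mathbf A'$ are simultaneously conjugate.
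\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:main} to the matrices $A_i\oplus A'_i$. The algebra $T$ that they generate is spanned by the words of length at most $N_n$. So the difference of the traces of the two blocks vanishes on $T$. This proves the first assertion.

Now suppose each sequence generates $\operatorname{Mat}_n(\K)$. Since the trace form is nondegenerate, an element $f\in F$ satisfies $f(\mathbf A)=0$ if and only if $f(\mathbf A')=0$. So some automorphism of $\operatorname{Mat}_n(\K)$ sends $A_i\mapsto A'_i$ for all $i$. It is inner by the Skolem--Noether theorem.
\end{proof}

The next proof is the duality argument of \cite[Theorem 11.4]{NT}.

\begin{corollary}
Suppose $A_1,\ldots,A_d$ generate $\End(V)$. Then the following {\rm(i), (ii)} are equivalent.
\begin{itemize}
\item[\rm(i)] Each word in $A_1,\ldots,A_d$ of length at most $N_n$ has the same trace as the reversed word.
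\item[\rm(ii)] There is a nondegenerate bilinear form $(\,,\,)$ on $V$ such that $(A_iu,v)=(u,A_iv)$ for all $u,v\in V$ and $1\le i\le d$.
\end{itemize}
\end{corollary}

\begin{proof}
Fix a basis of $V$. By Corollary \ref{cor:trace}, applied to the $A_i$ and their transposes, (i) holds if and only if there is an invertible matrix $G$ such that $A_i^{\mathsf T}G=GA_i$ for all $i$. Such matrices are exactly the Gram matrices of the forms in (ii).
\end{proof}

\begin{note}
By Specht's theorem \cite{Spe}, complex $n\times n$ matrices $X,Y$ are unitarily similar if and only if each word in $X$ and its conjugate transpose has the same trace as the corresponding word for $Y$. By Corollary \ref{cor:trace} it is enough to test the words of length at most $N_n$. This use of a length bound is standard; see \cite{Pap}.
\end{note}

\section{Directions for further research}

Our results do not decide Conjecture \ref{conj:paz} for $n\ge9$. We close with two problems.

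\begin{problem}
Lower the constant $\sqrt{14/3}$ in Theorem \ref{thm:main} to $2$. In our proof the constant is governed by the hypothesis $k\le\tau$ in Proposition \ref{prop:nb}. Find a lower bound for $n$ in terms of $b$ and $\tau$ when this hypothesis fails and $n>b$.
\end{problem}

\begin{problem}
Determine which sequences $\{\rho_t\}_{t=0}^{\ell}$ occur as the shape of a generating set of $\End(V)$.
\end{problem}

\bigskip\noindent
{\bf Keywords.} Length of an algebra, Paz's conjecture, matrix algebra, parameter array, free skew field.

\noindent
{\bf 2020 Mathematics Subject Classification.} 15A30, 16S50, 16P90, 16K40.

\end{document}
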